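\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\oP}{o_{\mathbb P}(1)}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sq}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}

\title[Evaporation of solitary waves]{Evaporation of solitary waves in a three-dimensional stochastic nonlinear Schr\"odinger equation}
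\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a non-integrable, undamped nonlinear Schr\"odinger equation on $\R^3$ with a random potential of strength $\sigma$ that is white in time and homogeneous in space. Under spectral assumptions of the kind used for deterministic asymptotic stability, we prove that a ground state survives on the kinetic timescale $\sigma^{-2}$, although it radiates a fraction of order one of its mass. Its mass converges to the solution of an explicit ordinary differential equation, and its momentum to a Gaussian martingale. We allow one internal mode, of arbitrary resonance order $N$, subject to a Fermi golden rule. This mode adds exactly $1/N$ times its excitation rate to the rate of mass loss.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Solitary waves and internal modes}
Let $f\in C^\infty([0,\infty);\R)$ satisfy $f(0)=0$, and put $g(u)=f(|u|^2)u$. For saturable or competing nonlinearities, the nonlinear Schr\"odinger (NLS) equation
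\begin{equation}\label{eq:nls}
\partial_tu=\cN(u):=i\Delta u+ig(u),\qquad x\in\R^3,
\end{equation}
has stable ground states $e^{i\omega t}Q_\omega$. Such waves model self-trapped light pulses and self-bound condensates.

A small perturbation of a ground state shifts its parameters and creates radiation, which disperses. It may also excite an \emph{internal mode}, that is, a localized oscillation of frequency $\lambda<\omega$. The linearized flow does not damp this oscillation. It decays because its $N$th harmonic radiates, where $(N-1)\lambda<\omega<N\lambda$. This mechanism, the nonlinear Fermi golden rule, goes back to Sigal~\cite{Si} and Buslaev and Perelman~\cite{BP}. Under spectral assumptions, asymptotic stability was proved in~\cite{Cu} without internal modes and in~\cite{GS,CMi,CMa} for general $N$.

\subsection{A random potential}
In a fluctuating medium the wave is perturbed at all times. The usual model is
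\begin{equation}\label{eq:snls}
\mathrm du=\cN(u)\dd t-i\sigma u\circ\mathrm dW,
\end{equation}
where $W$ is a real Wiener process that is smooth and stationary in space. Formal arguments predict that the wave diffuses and slowly loses mass to radiation~\cite{BKKS,MKS}. Both effects are of order one on the \emph{kinetic timescale} $t\sim\sigma^{-2}$.

Rigorous modulation theory for undamped stochastic equations was developed in~\cite{dBD,dBF}. It keeps the remainder small in the energy space. With probability tending to one, this is possible only for $t=o(\sigma^{-2})$. For the Korteweg--de Vries equation, Westdorp and Hupkes~\cite{WH} and Holmer and Zhang~\cite{HZ} have recently justified closed equations for the parameters. The latter work also gives survival with probability tending to one for $t=o(\sigma^{-2})$. Longer times have been reached in three other situations. With damping and parametric forcing, a spectral gap gives exponentially long stability~\cite{GWW}. In a slowly varying random potential, radiation is negligible and the wave moves as a particle~\cite{AS}. For the integrable equation in one dimension, Garnier~\cite{Ga} derived effective equations by inverse scattering within an adiabatic approximation.

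To our knowledge, it has remained open to follow a solitary wave of a non-integrable NLS equation through a noise-induced radiative loss of order one.

\subsection{The kinetic limit}
We solve this problem for \eqref{eq:snls} when the linearization is dispersive and has at most one internal mode (Theorem~\ref{thm:main}). With probability tending to one, the solution stays close in $L^\infty$ to a moving ground state throughout the kinetic timescale. In the time variable $\tau=\sigma^2t$, its mass obeys
\begin{equation}\label{eq:law}
\frac{\mathrm d}{\mathrm d\tau}\|Q_\omega\|_{L^2}^2=-\Gamma_c(\omega)-\frac1N\Gamma_d(\omega).
\end{equation}
Here $\Gamma_c>0$ is the rate of direct emission into the continuous spectrum, and $\Gamma_d$ is the rate at which the noise excites the internal mode. The result holds until the solution of \eqref{eq:law} leaves the range of frequencies where the assumptions are made.

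\subsection{Control of the radiation}
The radiation is not small in $L^2$, so the usual Lyapunov functional does not confine the solution. Three arguments replace it.

First, homogeneous noise produces dispersion from $L^2$ data. If $\zeta$ is a sample of the noise, then the mean square of $e^{it\Delta}(\zeta v)$ is pointwise $O(t^{-3}\|v\|_{L^2}^2)$. This is a form of the classical second-moment computation for the It\^o--Schr\"odinger model~\cite{DP}; see~\cite{FX} for decay under localized noise. It shows that the noise cannot refocus the accumulated radiation.

Second, we estimate the solution at time $t$ by linearizing around the wave that was present at time $t-L$. Re-centring the linearization on windows of fixed length is used in~\cite{GWW} in the presence of a spectral gap. We have no gap, so we keep the whole past in Duhamel's formula and use the integrable tail of the dispersive estimate.

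Third, we balance the mass, momentum and energy of the wave against those of the radiation. The non-resonant harmonics of the internal mode are removed by a refined profile in the spirit of Cuccagna and Maeda~\cite{CMa}. On short windows the balance law keeps the internal mode small. On long windows it gives \eqref{eq:law}.

\subsection{Outline}
Section~\ref{sec:prelim} contains the assumptions, the linear estimates and the definition of the rates. The theorem is stated in Section~\ref{sec:main}. We bound the radiation in Section~\ref{sec:rad} and pass to the limit in Section~\ref{sec:limit}. Two deterministic computations are placed in Appendices~\ref{app:profile} and~\ref{app:rates}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We regard $L^2=L^2(\R^3;\mathbb C)$ as a real Hilbert space with $\ip vw=\operatorname{Re}\int v\bar w$. Let $(\square_n)_{n\in\mathbb Z^3}$ be the unit cubes. The space $\ell^rH^s$ carries the norm $\|(\|v\|_{H^s(\square_n)})_n\|_{\ell^r}$. We set
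\[
X=\ell^8H^2,\qquad Y=\ell^{8/7}H^2,\qquad X_0=L^2+L^8,\qquad k(t)=(1+t)^{-9/8}\mathbf 1_{t\ge0}.
\]
Then $Y\subset H^2\subset X\subset L^8\cap L^\infty$, and translations are uniformly bounded on these spaces. The kernel $k$ is integrable and satisfies $k*k\lesssim k$.

The conserved quantities of \eqref{eq:nls} form the vector
\[
\cC(u)=\bigl(\|u\|_{L^2}^2,\ \ip{-i\nabla u}{u},\ E(u)\bigr),\qquad E(u)=\int\Bigl(|\nabla u|^2-\int_0^{|u|^2}f\Bigr)\dd x.
\]
For $p\in\R^3$ we put $O_p=(1,\ p-i\nabla,\ (p-i\nabla)^2)$. The symbol $\oP$ denotes a quantity that tends to zero in probability as $\sigma\to0$, uniformly in the time variables on which it depends.

\subsection{Stochastic set-up}
Let $W$ be the convolution of a real cylindrical Wiener process with a nonzero real Schwartz function, and let $(\mathcal F_t)$ be its augmented filtration. We write $\zeta$ for an independent copy of $W(1)$ and $\E_\zeta$ for the expectation over $\zeta$ alone. Thus
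\[
\E_\zeta\,\zeta(x)\zeta(x')=\int e^{i\xi\cdot(x-x')}\hat c(\xi)\dd\xi
\]
for an even Schwartz function $\hat c\ge0$. Put $\beta^2=\E_\zeta\zeta(0)^2$ and $\kappa=\E_\zeta|\nabla\zeta(0)|^2$.

We write stochastic integrands as linear maps $\Phi(\zeta)$. The squared Hilbert--Schmidt norm of such a map is $\E_\zeta\|\Phi(\zeta)\|^2$. Stationarity and Minkowski's inequality give
\begin{equation}\label{eq:mult}
\E_\zeta\|\zeta v\|_{H^2}^2\lesssim\|v\|_{H^2}^2,\qquad \E_\zeta\|\zeta v\|_{L^r}^8\lesssim\|v\|_{L^r}^8\quad(r=2,8).
\end{equation}
The It\^o form of \eqref{eq:snls} is
\[
\mathrm du=\bigl(\cN(u)-\tfrac12\sigma^2\beta^2u\bigr)\dd t-i\sigma u\dd W.
\]
The map $g$ is Lipschitz on bounded subsets of $H^2$. Hence the usual truncation argument gives a unique maximal solution with continuous paths in $H^2$, which exists as long as its $H^2$ norm is bounded. Its $L^2$ norm is conserved. For continuous $H^2$-valued processes with drift in $L^2$, It\^o's formula for $\cC$ is justified by frequency truncation, as in~\cite{dBD2}.

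\subsection{Solitary waves and linear stability}
Our first assumption is the existence of a stable branch.
\begin{enumerate}
\item[(H1)] On an open interval $I\subset(0,\infty)$ there is a smooth family $\omega\mapsto Q_\omega\in\mathcal S(\R^3)$ of positive radial solutions of $-\Delta Q+\omega Q=g(Q)$. The mass $m(\omega)=\|Q_\omega\|_{L^2}^2$ satisfies $m'>0$.
\end{enumerate}
We often omit the index $\omega$. With $g'$ the real derivative of $g$, define
\[
\cL=-\Delta+\omega-g'(Q),\qquad V=ig'(Q),\qquad A=-i\cL=i(\Delta-\omega)+V.
\]
The operator $\cL$ acts on real parts as $L_+$ and on imaginary parts as $L_-=-\Delta+\omega-f(Q^2)\ge0$. Spectra refer to the complexification of $A$.
\begin{enumerate}
\item[(H2)] The generalized kernel of $A_\omega$ is spanned by $iQ$, $\partial_\omega Q$, $\partial_lQ$ and $ix_lQ$ for $l=1,2,3$. Either there is no other eigenvalue for any $\omega\in I$, or for every $\omega\in I$ there is exactly one further pair $\pm i\lambda(\omega)$. In the second case the pair is algebraically simple and $(N-1)\lambda<\omega<N\lambda$ for a fixed integer $N\ge2$.
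\end{enumerate}
Let $1-P_\omega$ be the Riesz projection onto these eigenvalues. It has finite rank and is built from Schwartz functions that depend smoothly on $\omega$. The generalized kernel, the internal mode and $\operatorname{Ran}P$ are mutually orthogonal for the forms $\ip{i\,\cdot}{\cdot}$ and $\ip{\cL\,\cdot}{\cdot}$. In particular, $\operatorname{Ran}P$ is orthogonal to $Q$ and $i\nabla Q$ in $L^2$.
\begin{enumerate}
\item[(H3)] For each $\omega\in I$ there is $C_\omega$ such that, for all $t\ne0$,
\[
\|e^{tA}P\|_{L^2\to L^2}\le C_\omega,\qquad \|e^{tA}P\|_{L^1\to L^\infty}\le C_\omega|t|^{-3/2}.
\]
\end{enumerate}
By Erdo\u{g}an and Schlag~\cite[Theorems 1 and 2]{ES}, (H3) follows from (H1) and (H2) if $\pm i\omega$ are not resonances and $f(s)$ and $f(s)+2sf'(s)$ are positive for $0<s\le\max Q^2$. The sign condition holds, for example, for $f(s)=s/(1+s)$.

The internal mode is given by real radial functions with $L_+\psi_1=\lambda\psi_2$ and $L_-\psi_2=\lambda\psi_1$. Since $\lambda\ip{\psi_1}{\psi_2}=\ip{L_-\psi_2}{\psi_2}>0$, we may normalize $\ip{\psi_1}{\psi_2}=1$. For $z\in\mathbb C$ let $\psi[z]=\psi_1\operatorname{Re}z+i\psi_2\operatorname{Im}z$. Then
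\begin{equation}\label{eq:psi}
A\psi[z]=\psi[-i\lambda z],\qquad \ip{\cL\psi[z]}{\psi[z]}=\lambda|z|^2.
\end{equation}
If there is no internal mode, we set $z=0$ and $N=2$, and every term attached to the mode is read as zero.

\subsection{Dispersive estimates}
\begin{lemma}\label{lem:volterra}
Suppose that $0\le k_1\le C_0k$ and $\|k_1\|_{L^1}\le\frac12$. Let $a,c\ge0$ be locally bounded and supported in $[0,\infty)$. If $a\le c+k_1*a$, then $a\le c+Ck*c$, where $C$ depends only on $C_0$.
\end{lemma}
\begin{proof}
If $n$ nonnegative numbers sum to $t$, one of them is at least $t/n$. Hence $k_1^{*n}(t)\le n2^{1-n}C_0k(t/n)\lesssim n^32^{-n}k(t)$. Now iterate the inequality.
\end{proof}

\begin{proposition}\label{prop:disp}
For $t\ge0$, and locally uniformly in $\omega\in I$,
\begin{equation}\label{eq:disp}
\|e^{it\Delta}v\|_X+\|e^{tA}Pv\|_X\lesssim k(t)\|v\|_Y.
\end{equation}
\end{proposition}
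\begin{proof}
Interpolation in (H3) gives the bound $t^{-9/8}$ from $L^{8/7}$ to $L^8$. We have $\ell^{8/7}L^2\subset L^2\cap L^{8/7}$ and $X_0\subset\ell^8L^2$, so $e^{tA}P$ maps $\ell^{8/7}L^2$ to $\ell^8L^2$ with norm $O(k(t))$. Interior elliptic regularity gives $\|v\|_{\ell^rH^2}\simeq\|v\|_{\ell^rL^2}+\|Av\|_{\ell^rL^2}$. This proves \eqref{eq:disp} for fixed $\omega$, and the free group is treated in the same way.

For uniformity, fix $\omega_1$, let $\omega$ be close to $\omega_1$, and put $v(s)=e^{sA_\omega}P_\omega v_0$. For given $t$, the function $w(s)=e^{i(\omega-\omega_1)(s-t)}v(s)$ solves $w'=A_{\omega_1}w+B(s)w$, where
\[
\|B(s)\|_{X\to Y}\lesssim\min\{1,|\omega-\omega_1|(1+t-s)\}.
\]
Also $\|(1-P_{\omega_1})v(t)\|_X\lesssim|\omega-\omega_1|\|v(t)\|_X$. Duhamel's formula for $P_{\omega_1}w(t)$ therefore gives $\|v\|_X\le Ck\|v_0\|_Y+k_1*\|v\|_X$, with $k_1\lesssim k$ and $\|k_1\|_{L^1}\to0$ as $\omega\to\omega_1$. Apply Lemma~\ref{lem:volterra}.
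\end{proof}

For an integrand $\Phi$ define
\[
\sq\Phi^2=\bigl\|\bigl(\E_\zeta\|\Phi(\zeta)\|_{H^2(\square_n)}^2\bigr)_n\bigr\|_{\ell^4}.
\]
Then $\sq\Phi^2\le\E_\zeta\|\Phi(\zeta)\|_{H^2}^2$ and $\sq\Phi^8\le\E_\zeta\|\Phi(\zeta)\|_X^8$.

\begin{proposition}[Stochastic dispersive estimate]\label{prop:stoch}
For predictable $\Phi_s$, for $v\in H^2$ and for $t\ge0$,
\begin{align}
\Bigl\|\int\Phi_s(\mathrm dW(s))\Bigr\|_{L^8(\Omega;X)}^2&\lesssim\int\bigl\|\sq{\Phi_s}\bigr\|_{L^8(\Omega)}^2\dd s,\label{eq:bdg}\\
\sq{\zeta\mapsto e^{it\Delta}(\zeta v)}&\lesssim k(t)\|v\|_{H^2}.\label{eq:key}
\end{align}
\end{proposition}
\begin{proof}
For \eqref{eq:bdg}, apply the Burkholder--Davis--Gundy (BDG) inequality in each $H^2(\square_n)$ and sum over $n$. Then use Minkowski's inequality in $L^4(\Omega;\ell^4)$.

For $t\le1$, \eqref{eq:key} follows from \eqref{eq:mult}. For $t\ge1$, Galilean invariance gives
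\[
\E_\zeta|e^{it\Delta}(\zeta v)(x)|^2=\int|e^{it\Delta}(e^{i\xi\cdot}v)(x)|^2\hat c(\xi)\dd\xi=\int|e^{it\Delta}v(x-2t\xi)|^2\hat c(\xi)\dd\xi.
\]
This function of $x$ is at most $(2t)^{-3}\|\hat c\|_{L^\infty}\|v\|_{L^2}^2$, and its integral is $\|\hat c\|_{L^1}\|v\|_{L^2}^2$. Its integrals over the cubes therefore have $\ell^4$ norm $O(t^{-9/4}\|v\|_{L^2}^2)$. Derivatives are handled by the Leibniz rule, since derivatives of $\zeta$ also have bounded integrable spectral densities.
\end{proof}

\subsection{Emission rates}
The following lemma is proved in Appendix~\ref{app:profile}.

\begin{lemma}[Refined profile]\label{lem:profile}
There are polynomials in $(z,\bar z)$,
\[
\Psi(\omega,z)=Q+\psi[z]+O(|z|^2),\qquad(\alpha_\omega,\alpha_z,\alpha_\gamma)=(0,-i\lambda z,\omega)+O(|z|^2)\in\R\times\mathbb C\times\R,
\]
and a homogeneous polynomial $K_\omega(z)\in\operatorname{Ran}P$ of degree $N$, such that
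\begin{equation}\label{eq:profile}
\cN(\Psi)=\alpha_\omega\partial_\omega\Psi+D_z\Psi[\alpha_z]+i\alpha_\gamma\Psi+K_\omega(z)+O(|z|^{N+1})\quad\text{in }\mathcal S.
\end{equation}
All coefficients are smooth in $\omega$, and those of $\Psi$ and $K$ are radial Schwartz functions.
\end{lemma}

The outgoing wave produced by the source $K$ is
\[
\rho_\omega(z)=\int_0^\infty e^{sA}K_\omega(e^{i\lambda s}z)\dd s\in X.
\]
Expand $(V\rho_\omega+K_\omega)(e^{-i\lambda t})=\sum_{|l|\le N}e^{-il\lambda t}F_l$. With the unitary Fourier transform and the Dirac mass $\delta_0$, put
\[
j(\omega)=2\pi\int\delta_0(|\xi|^2+\omega-N\lambda)\,|\hat F_N(\xi)|^2\dd\xi\ge0.
\]
Our last assumption is the Fermi golden rule.
\begin{enumerate}
\item[(H4)] If there is an internal mode, then $j>0$ on $I$.
\end{enumerate}
Finally, let $h_\omega(\zeta)=P(-i\zeta Q)$ and define
\begin{equation}\label{eq:rates}
\Gamma_c=\E_\zeta\lim_{t\to\infty}\|e^{tA}h(\zeta)\|_{L^2}^2,\qquad
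\Gamma_d=\E_\zeta\Bigl(\int\zeta Q\psi_1\Bigr)^2,\qquad
\Sigma=\frac1{m^2}\E_\zeta\Bigl(\int Q^2\nabla\zeta\Bigr)^{\otimes2}.
\end{equation}
The next lemma is proved in Appendix~\ref{app:rates}.

\begin{lemma}\label{lem:rates}
The functions $\rho$, $j$, $\Gamma_c$, $\Gamma_d$ and $\Sigma$ are well defined and continuous in $\omega$, and $\Gamma_c>0$. The mean of
\[
\cJ(\omega,p,z):=2\ip{O_p\rho(z)}{V\rho(z)+K(z)}
\]
over the argument of $z$ equals $j|z|^{2N}(1,p,|p|^2-\omega+N\lambda)$. Moreover,
\begin{multline}\label{eq:linflux}
\E_\zeta\Bigl[\ip{O_ph}{h}+\int_0^\infty2\ip{O_pe^{sA}h}{Ve^{sA}h}\dd s\Bigr]\\
=\Gamma_c\,(1,p,|p|^2-\omega)+(0,0,\kappa m-\lambda\Gamma_d-m\tr\Sigma).
\end{multline}
\end{lemma}

\section{Main result}\label{sec:main}
Fix $\omega_0\in I$ and $p_0\in\R^3$, and put $\Gamma=\Gamma_c+\Gamma_d/N$. Since $\Gamma$ is continuous and positive, the equation
\begin{equation}\label{eq:ode}
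m'(\bar\omega)\frac{\mathrm d\bar\omega}{\mathrm d\tau}=-\Gamma(\bar\omega),\qquad\bar\omega(0)=\omega_0,
\end{equation}
has a unique maximal solution $\bar\omega\colon[0,T_{\max})\to I$. With $B$ a standard Brownian motion in $\R^3$, let
\[
\bar p(\tau)=p_0+\int_0^\tau\Sigma(\bar\omega)^{1/2}\dd B,\qquad\bar y(\tau)=2\int_0^\tau\bar p(\tau')\dd\tau'.
\]

\begin{theorem}[Kinetic limit]\label{thm:main}
Assume \textup{(H1)--(H4)} and let $0<T<T_{\max}$. Let $u$ solve \eqref{eq:snls} with $u(0)=e^{ip_0\cdot x}Q_{\omega_0}$. There are stopping times $t_*\le T\sigma^{-2}$, smaller than the lifetime of $u$, and continuous adapted processes $\omega,p,y,\gamma$, constant after $t_*$, with the following properties as $\sigma\to0$.
\begin{enumerate}
\item $\PP[t_*=T\sigma^{-2}]\to1$.
\item In probability,
\[
\sup_{t\le t_*}\bigl\|u(t)-e^{i(\gamma(t)+p(t)\cdot(x-y(t)))}Q_{\omega(t)}(x-y(t))\bigr\|_{L^\infty}\to0.
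\]
\item The process $\tau\mapsto(\omega,p,\sigma^2y)(\sigma^{-2}\tau)$ converges in law to $(\bar\omega,\bar p,\bar y)$ in $C([0,T];\R^7)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The $L^\infty$ norm cannot be replaced by the $L^2$ norm. By conservation of mass, the squared $L^2$ norm of the remainder at time $\sigma^{-2}\tau$ converges to $m(\omega_0)-m(\bar\omega(\tau))$, which is positive for $\tau>0$.
\end{remark}

\begin{remark}
The golden rule coefficient $j$ does not appear in \eqref{eq:ode}. By \eqref{eq:slave} below, the amplitude of the internal mode adjusts so that $Nj|z|^{2N}$ and $\sigma^2\Gamma_d$ have the same average.
\end{remark}

\begin{remark}
As in the deterministic theory, the spectral conditions and the golden rule are hypotheses. We do not verify them for a specific $f$, and we do not treat several internal modes. Numerically, the closely related equation for quantum droplets has a range of masses with no internal mode and a range with a single radial one~\cite{Pe}.
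\end{remark}

\section{Proof of the radiation bounds}\label{sec:rad}
Fix a compact interval $I_0\subset I$ whose interior contains $\bar\omega([0,T])$. Put
\[
\mu_0=1+\frac{T\max_{I_0}\Gamma_d}{N\min_{I_0}j},
\]
or $\mu_0=1$ if there is no internal mode. We use large parameters $R_1,R_2,L$ and small parameters $\delta,\sigma$, chosen in this order. Implicit constants may depend on $T,I_0,R_1$. They do not depend on $L,\delta,\sigma$, and until Section~\ref{sec:local} they do not depend on $R_2$. The letter $\eps$ denotes a deterministic quantity that tends to zero with $\delta$ for fixed $R_1,R_2,L$. It may change from line to line, and $\sigma$ is always small in terms of $\delta$.

\subsection{Modulation}
For $q=(\omega,z,p,y,\gamma)$ define
\[
G_qv=e^{i(\gamma+p\cdot(x-y))}v(x-y),\qquad\Theta(q)=G_q\Psi(\omega,z),\qquad U(q)=G_qQ_\omega.
\]
We decompose
\begin{equation}\label{eq:decomp}
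u=\Theta(q)+\eta,\qquad\eta=G_qr,\qquad P_\omega r=r.
\end{equation}
The constraint reads $\ip{u-\Theta(q)}{G_q\chi_l(\omega)}=0$, where the $\chi_l$ form a smooth Schwartz basis of $(\operatorname{Ran}P)^\perp$. These equations are smooth in $q$ and $u\in X_0$. At $z=0$, the map $G_q^{-1}D\Theta(q)$ is an isomorphism onto $\operatorname{Ran}(1-P)$. The implicit function theorem gives smooth local solutions $q=\mathbf q(u)$ on balls in $X_0$ around the waves $U$. Their radii and the bounds on their derivatives are uniform for $\omega\in I_0$ and $|p|\le R_1$.

We continue $q(t)=\mathbf q(u(t))$ from $q(0)=(\omega_0,0,p_0,0,0)$. It is a semimartingale, and we denote its martingale part by $M$. Put $\mu(t)=\int_0^t|z|^{2N}$. Let $t_*$ be the smaller of $T\sigma^{-2}$ and the first time at which one of the following occurs:
\begin{equation}\label{eq:stop}
\begin{gathered}
\omega\in\partial I_0,\qquad|p|=R_1,\qquad\mu=\mu_0,\qquad\|\eta\|_{H^2}=R_2,\\
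|z|=\delta,\qquad\|\eta\|_{L^\infty}=\delta,\qquad\sup_{(t-1)_+\le s\le t}|M(t)-M(s)|=\sigma^{2/3}.
\end{gathered}
\end{equation}
Up to $t_*$ we have $\|\eta\|_{L^2}\lesssim1$ and thus $\|\eta\|_{L^8}\lesssim\delta^{3/4}$. So both $u$ and the decomposition exist on $[0,t_*]$. We write
\[
a=\|\eta\|_X,\qquad b=|z|^N,\qquad\bar a=|z|+a,
\]
and extend these functions by zero outside $[0,t_*]$. We set $\mu=0$ for negative times.

\begin{lemma}\label{lem:mod}
Let $\cV(q)=(\alpha_\omega,\alpha_z,0,2p,\alpha_\gamma+|p|^2)$. On $[0,t_*]$ we have $\mathrm d\langle M\rangle\lesssim\sigma^2\dd t$ and
\begin{align}
\mathrm dq&=\bigl(\cV(q)+O(\delta(a+b)+\sigma^2)\bigr)\dd t+\mathrm dM,\label{eq:q}\\
\mathrm d\eta&=\bigl(\cN(\eta)-\tfrac12\sigma^2\beta^2\eta+F\bigr)\dd t+\sigma\bigl(-i\eta\dd W+H(\mathrm dW)\bigr).\label{eq:eta}
\end{align}
The coefficients satisfy
\begin{gather}
\|F-G_q(Vr+K(z))\|_Y\lesssim\delta(a+b)+\sigma^2,\qquad\|g(\eta)\|_Y\lesssim\delta^{1/2}R_2^{3/2}a,\label{eq:F}\\
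\E_\zeta\|H(\zeta)\|_Y^8\lesssim1,\qquad\E_\zeta\|H(\zeta)-G_qh(\zeta(\cdot+y))\|_Y^8\lesssim\bar a^8.\label{eq:H}
\end{gather}
\end{lemma}
\begin{proof}
We first compute $\dot q=D\mathbf q(u)[\cN(u)]$. For $u=G_qv$, equation \eqref{eq:nls} becomes
\begin{equation}\label{eq:frame}
\partial_tv=\cN(v)+(\dot y-2p)\cdot\nabla v-i(\dot\gamma+\dot p\cdot x-p\cdot\dot y+|p|^2)v.
\end{equation}
Insert $v=\Psi+r$ and $\dot q=\cV(q)+\mathfrak e$, use \eqref{eq:profile}, and differentiate $\ip r{\chi_l(\omega)}=0$. Since $\ip{Ar+K}{\chi_l}=0$, we obtain a uniformly invertible linear system for $\mathfrak e$ with right-hand side
\[
O\bigl((|z|+\|r\|_{L^\infty})\|r\|_{L^\infty}+|z|^{N+1}\bigr).
\]
Thus $|\mathfrak e|\lesssim\delta(a+b)$.

Now apply It\^o's formula in $L^2$ to $\mathbf q$ and to $\Pi=\Theta\circ\mathbf q$, which is smooth from $X_0$ to $Y$. By \eqref{eq:mult} and conservation of mass, the It\^o corrections are $O(\sigma^2)$. This gives \eqref{eq:q} and \eqref{eq:eta} with
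\begin{align*}
F&=i\bigl(g(\Theta+\eta)-g(\Theta)-g(\eta)\bigr)+G_qK-D\Theta[\mathfrak e]+O_Y(|z|^{N+1}+\sigma^2),\\
H(\zeta)&=-i\zeta\Theta+D\Pi(u)[i\zeta u].
\end{align*}
The expression $g(\Theta+\eta)-g(\Theta)-g(\eta)-g'(\Theta)\eta$ vanishes when $\Theta=0$, and it vanishes to second order in $\eta$. The first bound in \eqref{eq:F} follows from this and the inequality $\|\nabla\eta\|_{L^4}^2\lesssim\|\eta\|_{L^\infty}\|\eta\|_{H^2}$ on each cube. In the same way,
\[
\|g(\eta)\|_{H^2(\square_n)}\lesssim\|\eta\|_{L^\infty(\square_n)}^2\|\eta\|_{H^2(\square_n)}\lesssim\delta^{1/2}\|\eta\|_{H^2(\square_n)}^{5/2}.
\]
H\"older's inequality with $\frac78=\frac34+\frac18$ gives the second bound.

Finally, $D\Pi(u)=G_q(1-P)G_q^{-1}+O(\bar a)$ as an operator from $X_0$ to $Y$. So \eqref{eq:H} follows from \eqref{eq:mult}, applied to $\zeta u$ in $L^2$ and to $\zeta\eta$ in $L^8$.
\end{proof}

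Put $S(t)=e^{it\Delta-\sigma^2\beta^2t/2}$. For deterministic $t_0$ define
\[
Z_{t_0}(t)=\sigma\int_0^{t_0\wedge t\wedge t_*}S(t-s)\bigl(-i\eta\dd W+H(\mathrm dW)\bigr),\qquad Z=Z_\infty.
\]
For small $\delta$ and $t\le t_*$ we then have
\begin{equation}\label{eq:mild}
\eta(t)=Z(t)+\int_0^tS(t-s)(F+ig(\eta))\dd s,\qquad\|F+ig(\eta)\|_Y\lesssim a+b+\sigma^2.
\end{equation}

\subsection{Frozen frames}
Given $t$, let $t_0=(t-L)_+$. Let $q^\circ(s)$, $s\in\R$, solve
\[
\dot q^\circ=\bigl(0,-i\lambda(\omega^\circ)z^\circ,0,2p^\circ,\omega^\circ+|p^\circ|^2\bigr),\qquad q^\circ(t_0)=q(t_0\wedge t_*).
\]
This path is $\mathcal F_{t_0}$-measurable. Whenever we use it, $A,V,P,K,\rho,h$ are evaluated at $\omega^\circ$. Put
\[
n(t)=a(t)+b(t)+\int_{t-L}^t(a+b)\dd s+\sigma.
\]

\begin{lemma}\label{lem:freeze}
Let $t_0\le s\le t\le t_*$. Then
\begin{equation}\label{eq:mismatch}
|(\omega,p,y,\gamma)(s)-(\omega^\circ,p^\circ,y^\circ,\gamma^\circ)(s)|\le C_L\Bigl(\delta\int_{t_0}^s\bar a+\sigma^{2/3}\Bigr)\le\eps.
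\end{equation}
Every monomial of degree $N$ in $(z,\bar z)$ changes by at most $\eps n(t)$ when $z(s)$ is replaced by $z^\circ(s)$. In particular, $b(s)+|z^\circ|^N\lesssim b(t)+\eps n(t)$.
\end{lemma}
\begin{proof}
Integrating \eqref{eq:q}, first for $(\omega,p)$ and then for $(y,\gamma)$, gives \eqref{eq:mismatch}. Let $d=\sup_{[t_0,t]}|z-z^\circ|$. Since $|z^\circ|$ is constant, $\sup_{[t_0,t]}|z|\le|z(t)|+2d$. The equation for $z$ therefore yields
\[
d\le\eps\Bigl(|z(t)|+\int_{t_0}^ta\Bigr)+C_L\sigma^{2/3}.
\]
The monomial changes by $O(|z(t)|^{N-1}d+d^N)$. To conclude, use $|z|^{N-1}\sigma^{2/3}\le\delta|z|^N+\delta^{1-N}\sigma^{2N/3}$ and $\sigma^{2N/3}=o(\sigma)$.
\end{proof}

For $s\le t\le t_*$ put
\[
w(s)=e^{\sigma^2\beta^2(s-t)/2}G_{q^\circ(s)}^{-1}\eta(s),
\]
and obtain $Z^\circ$ from $Z$ by the same transformation. By \eqref{eq:frame}, this transformation turns $S(s)$ into $e^{is(\Delta-\omega^\circ)}$. Hence \eqref{eq:mild} says that $w-Z^\circ$ vanishes at time zero and solves
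\[
\partial_s(w-Z^\circ)=A(w-Z^\circ)+VZ^\circ+\mathcal R,
\]
where $\mathcal R$ is the transform of $F+ig(\eta)$ minus $Vw$. Consequently,
\begin{equation}\label{eq:rep}
Pw(t)=PZ^\circ(t)+\int_0^te^{(t-s)A}P\bigl(VZ^\circ(s)+\mathcal R(s)\bigr)\dd s.
\end{equation}
The operator $G_qV_\omega G_q^{-1}\colon X\to Y$ is bounded and Lipschitz in $q$. So \eqref{eq:F} and Lemma~\ref{lem:freeze} give
\begin{align}
\|\mathcal R(s)\|_Y&\lesssim(\eps+\mathbf 1_{s<t_0})a(s)+b(s)+\sigma^2,&&0\le s\le t,\label{eq:R1}\\
\|\mathcal R(s)-K(z^\circ(s))\|_Y&\le\eps(a(s)+n(t)),&&t_0\le s\le t.\label{eq:R2}
\end{align}
The constraint in \eqref{eq:decomp} and the bound \eqref{eq:mismatch} give
\begin{equation}\label{eq:disc}
\|(1-P)w(t)\|_X\le\eps a(t).
\end{equation}

\subsection{Global bounds}
\begin{proposition}\label{prop:bounds}
For sufficiently small $\delta$,
\begin{gather}
a\lesssim\|Z\|_X+k*(\|Z\|_X+b+\sigma^2),\label{eq:a}\\
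\|Z_{t_0}(t)\|_{L^8(\Omega;X)}\lesssim\sigma(1+(t-t_0)_+)^{-5/8},\label{eq:Z}\\
\E\sup_{t\le t_*}\|\eta\|_{H^2}^8\lesssim1,\qquad\sup_{t\le t_*}\|\eta\|_{L^\infty}\lesssim\delta^N+\oP.\label{eq:sup}
\end{gather}
\end{proposition}
\begin{proof}
By \eqref{eq:disp}, \eqref{eq:rep}, \eqref{eq:R1} and \eqref{eq:disc},
\[
a\lesssim\|Z\|_X+k*(\|Z\|_X+b+\sigma^2)+\eps a+\bigl((\eps+\mathbf 1_{(L,\infty)})k\bigr)*a.
\]
Take one sufficiently large $L$ and then $\delta$ small. Lemma~\ref{lem:volterra} gives \eqref{eq:a}.

Let $\varphi(t)=1+\|\sup_{s\le t\wedge t_*}\|\eta(s)\|_{H^2}\|_{L^8(\Omega)}$. Propositions~\ref{prop:disp} and~\ref{prop:stoch}, together with \eqref{eq:H}, give \eqref{eq:Z} with an additional factor $\varphi(t)$. Expanding the square and using \eqref{eq:disp}, we find for any $\tilde F$ that
\[
\Bigl\|\int_0^tS(t-s)\tilde F\dd s\Bigr\|_{H^2}^2\lesssim\iint k(|s-s'|)\|\tilde F(s)\|_Y\|\tilde F(s')\|_Y\dd s\dd s'\lesssim\int_0^t\|\tilde F\|_Y^2\dd s.
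\]
So \eqref{eq:mild}, \eqref{eq:a} and $\mu\le\mu_0$ imply
\[
\|\eta(t)\|_{H^2}^2\lesssim1+\|Z(t)\|_{H^2}^2+\int_0^t\|Z\|_X^2\dd s.
\]
The process $S(-t)Z(t)$ is an $H^2$-valued martingale, and $S(\pm t)$ is uniformly bounded on $H^2$ for $t\le T\sigma^{-2}$. The BDG inequality now gives $\varphi(t)^2\lesssim1+\sigma^2\int_0^t\varphi^2$. Gr\"onwall's lemma proves \eqref{eq:Z} and the first bound in \eqref{eq:sup}.

Let $\mathcal Z=\|Z\|_{L^8(0,T\sigma^{-2};X)}$. By \eqref{eq:Z}, $\|\mathcal Z\|_{L^8(\Omega)}\lesssim\sigma^{3/4}$. By \eqref{eq:mild} and \eqref{eq:a},
\[
\|\eta(t)-Z(t)\|_X\lesssim\delta^N+\sigma^2+\mathcal Z.
\]
It remains to show that $\|Z(t)\|_{L^\infty}=\oP$. Extend $Z$ by zero to negative times. For each $t$ there is $s\in[t-\sigma,t]$ with $\|Z(s)\|_X\le\sigma^{-1/8}\mathcal Z=\oP$. Since $H^{7/4}\subset L^\infty$,
\[
\|(S(t-s)-1)Z(s)\|_{L^\infty}\lesssim\sigma^{1/8}\|Z(s)\|_{H^2}=\oP.
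\]
Finally, the BDG inequality and a sum over unit intervals give
\[
\E\sup_{0\le t-s\le1}\|Z(t)-S(t-s)Z(s)\|_{H^2}^8\lesssim\sigma^6.\qedhere
\]
\end{proof}

By \eqref{eq:a} and \eqref{eq:Z} we have $\E\int(a^2+b^2)\dd t\lesssim1$. Since $\bar a\lesssim R_2$, H\"older's inequality yields
\begin{equation}\label{eq:mean}
\sigma^2\,\E\int\bar a^{\,l}\dd t\to0\qquad(l\ge1).
\end{equation}

\subsection{The radiation near the wave}\label{sec:local}
To leading order, the radiation consists of the outgoing wave of the internal mode and a Gaussian field. Define
\[
\cG(t)=\int_{t_0}^te^{(t-s)A}h\bigl(\mathrm dW(s,\cdot+y^\circ(s))\bigr),\qquad\hat w(t)=\rho(z^\circ(t))+\sigma\cG(t).
\]
Given $\mathcal F_{t_0}$, the field $\cG(t)$ is centred Gaussian. By \eqref{eq:disp} and \eqref{eq:bdg}, the conditional eighth moment of $\|\cG(t)\|_X$ is bounded independently of $L$. From now on $w(t)$ is always taken in the frame associated with $t$.

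\begin{proposition}\label{prop:local}
For $t\le t_*$,
\begin{equation}\label{eq:local}
\|w(t)-\hat w(t)\|_{X_0}\lesssim\eps n(t)+L^{-1/8}b(t)+\bigl(k\mathbf 1_{(L,\infty)}\bigr)*(a+b)(t)+\sigma\,\Xi(t),
\end{equation}
where $\Xi\ge0$ satisfies $\limsup_{\sigma\to0}\sigma^2\E\int_0^{T\sigma^{-2}}\Xi^8\dd t\lesssim L^{-1}$.
\end{proposition}
\begin{proof}
We have
\[
\int_{t_0}^te^{(t-s)A}K(z^\circ(s))\dd s=\rho(z^\circ(t))+O_X(L^{-1/8}|z^\circ|^N).
\]
This also holds for $t<L$, because then $z^\circ=0$. By \eqref{eq:R1}--\eqref{eq:disc}, it remains to compare $\sigma\cG(t)$ with the terms of \eqref{eq:rep} that contain $Z^\circ$. Let $\sigma\Xi(t)$ be the $X_0$ norm of the difference if $t\le t_*$, and zero otherwise.

Split $Z=Z_{t_0}+(Z-Z_{t_0})$. The first part vanishes for $t\le L$. For $t>L$ its contribution is bounded in $X$ by a multiple of
\[
\|Z_{t_0}(t)\|_X+\int_0^tk(t-s)\|Z_{t_0}(s)\|_X\dd s.
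\]
By \eqref{eq:Z}, this is $O(\sigma L^{-1/8})$ in $L^8(\Omega)$.

The frame is $\mathcal F_{t_0}$-measurable. By the stochastic Fubini theorem, the second part therefore contributes
\[
\sigma\int_{t_0}^t\mathbf 1_{s\le t_*}\,e^{\sigma^2\beta^2(s-t)/2}e^{(t-s)A}PG_{q^\circ(s)}^{-1}\bigl(H(\mathrm dW)-i\eta\dd W\bigr).
\]
Call a process $x(t)$ negligible if $\sigma^2\E\int_0^{T\sigma^{-2}}\|x\|_{X_0}^8\dd t\to0$. We divide the last integral by $\sigma$ and consider its two terms.

The term with $H$ differs by a negligible process from the integral defining $\cG$ with $\mathbf 1_{s\le t_*}$ inserted. This follows from the BDG inequality in $H^2$, \eqref{eq:H}, \eqref{eq:mismatch} and \eqref{eq:mean}. The indicator has no effect on the event $\{t\le t_*\}$.

For the term with $\eta$, let $\chi_\nu$ be a smooth cutoff to frequencies $|\xi|\lesssim\nu$. For $0\le s\le L$,
\[
\|e^{sA}P\chi_\nu\|_{L^8\to X}\le C_{L,\nu},\qquad\|e^{sA}P(1-\chi_\nu)\|_{H^2\to L^2}\le C_L\nu^{-2}.
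\]
The first bound follows from Duhamel's formula, since $e^{is\Delta}\chi_\nu$ has a Schwartz kernel. The low frequencies give a negligible process by \eqref{eq:bdg}, \eqref{eq:mult} and \eqref{eq:mean}. The high frequencies give $O(C_LR_2\nu^{-2})$ in $L^8(\Omega;L^2)$. Let $\sigma\to0$ and then $\nu\to\infty$.
\end{proof}

\section{Proof of the kinetic limit}\label{sec:limit}

\subsection{The balance law}
Define a martingale $\cM$ on $[0,t_*]$ by
\[
\mathrm d\cM=-\sigma\int Q_\omega(x-y)^2\,\nabla\mathrm dW(t,x)\dd x,\qquad\mathrm d\langle\cM\rangle=\sigma^2m^2\Sigma\dd t.
\]
For $0\le s\le t\le t_*$ define $\mathcal E(s,t)$ by
\begin{equation}\label{eq:balance}
\begin{aligned}
\cC(\Theta)\big|_s^t={}&-\int_s^t(1,p,|p|^2-\omega)\,(\sigma^2\Gamma_c+jb^2)\dd t'+\int_s^t(0,\mathrm d\cM,2p\cdot\mathrm d\cM)\\
&+(0,0,1)\int_s^t\bigl(\sigma^2(\lambda\Gamma_d+m\tr\Sigma)-N\lambda jb^2\bigr)\dd t'+\mathcal E(s,t),
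\end{aligned}
\end{equation}
where all coefficients are evaluated at $q(t')$.

\begin{proposition}\label{prop:balance}
Let $\theta>0$. If $\delta$ is sufficiently small, there are random variables $\Upsilon=\Upsilon_\sigma\ge0$ with $\E\Upsilon\le1$ such that, for all $0\le s\le t\le t_*$,
\[
|\mathcal E(s,t)|\le\theta(\delta^2+\mathcal B)+\oP,\qquad\mathcal B:=\mu(t)-\mu(s-\sigma^{-1/2})+(\sigma^2(t-s))^{3/4}\Upsilon.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: It\^o's formula.} For real $\epsilon$ we have
\[
\cC(e^{-i\epsilon\zeta}u)=\cC(u)-\epsilon\Bigl(0,\int|u|^2\nabla\zeta,\ 2\int\operatorname{Im}(\bar u\nabla u)\cdot\nabla\zeta\Bigr)+\epsilon^2\Bigl(0,0,\int|u|^2|\nabla\zeta|^2\Bigr).
\]
The linear term gives the martingale part of $\cC(u)$, and the drift of $\cC(u)$ is $\sigma^2(0,0,\kappa\|u\|_{L^2}^2)$. By \eqref{eq:eta}, $\mathrm d\cC(\eta)$ consists of the same terms with $\eta$ in place of $u$, together with
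\[
D\cC(\eta)[F]\dd t+\sigma D\cC(\eta)[H(\mathrm dW)]+\sigma^2\E_\zeta\Bigl(D^2\cC(\eta)[-i\zeta\eta,H]+\tfrac12D^2\cC(\eta)[H,H]\Bigr)\dd t.
\]
We subtract the two formulas. The terms involving only $\eta$ cancel, and each remaining term has a localized factor. Using \eqref{eq:H}, we obtain
\begin{equation}\label{eq:ito}
\mathrm d\bigl(\cC(u)-\cC(\eta)\bigr)=-D\cC(\eta)[F]\dd t+\sigma^2\bigl((0,0,\kappa m)-\E_\zeta\ip{O_ph}h\bigr)\dd t+(0,\mathrm d\cM,2p\cdot\mathrm d\cM),
\end{equation}
up to a drift $O(\sigma^2\bar a)$ and a martingale with bracket $O(\sigma^2\bar a^2)\dd t$. Both errors integrate to $\oP$ by \eqref{eq:mean}.

Since $r$ is orthogonal to $Q$ and $i\nabla Q$, we have $D\cC(U)[\eta]=0$. Therefore, by \eqref{eq:sup},
\begin{equation}\label{eq:bdry}
|\cC(u)-\cC(\eta)-\cC(\Theta)|\lesssim|z|\|\eta\|_{L^\infty}+\|\eta\|_{L^\infty}^2\lesssim\delta^3+\oP.
\end{equation}

\emph{Step 2: replacing the radiation.} In the frame associated with a time $t'$, let
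\[
\cJ_{t'}(v)=2\ip{O_{p^\circ}v}{Vv+K(z^\circ(t'))}.
\]
By \eqref{eq:F} and \eqref{eq:R2}, $D\cC(\eta)[F]=\cJ_{t'}(w)+O(\eps n^2)$ at time $t'$. Moving $O_{p^\circ}$ away from the difference $w-\hat w$ gives
\[
|\cJ_{t'}(w)-\cJ_{t'}(\hat w)|\lesssim\|w-\hat w\|_{X_0}\bigl(a+b+\eps n+\sigma\|\cG\|_X\bigr).
\]
To integrate this bound, define
\[
\Upsilon=c\,\sigma^{-3/2}\bigl\|\,\|Z\|_X+\sigma+\sigma\|\cG\|_X+\sigma L^{1/8}\Xi\,\bigr\|_{L^8(0,T\sigma^{-2})}^2.
\]
By \eqref{eq:Z} and Proposition~\ref{prop:local}, we can choose $c>0$ independently of $L$ and $\delta$ so that $\E\Upsilon\le1$ for small $\sigma$.

For any function $x$ and any fixed integrable kernel $k_1$ supported in $[0,\infty)$,
\begin{align*}
\|x\|_{L^2(s,t)}^2&\le(\sigma^2(t-s))^{3/4}\sigma^{-3/2}\|x\|_{L^8}^2,\\
\|k_1*b\|_{L^2(s,t)}&\le\|k_1\|_{L^1}\bigl(\mu(t)-\mu(s-\sigma^{-1/2})\bigr)^{1/2}+o(1).
\end{align*}
The second inequality follows by cutting $k_1$ at $\sigma^{-1/2}$ and using $\mu\le\mu_0$. With \eqref{eq:a} and \eqref{eq:local}, we deduce
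\begin{gather*}
\bigl\|a+b+\sigma+\sigma\|\cG\|_X\bigr\|_{L^2(s,t)}^2+L^{-2}\|n\|_{L^2(s,t)}^2\lesssim\mathcal B+o(1),\\
\|w-\hat w\|_{L^2(s,t;X_0)}^2\lesssim(\eps+L^{-1/4})\mathcal B+o(1).
\end{gather*}
So we may replace $D\cC(\eta)[F]$ by $\cJ_{t'}(\hat w)$, with an integrated error $O((\eps+L^{-1/8})\mathcal B)+\oP$.

\emph{Step 3: averaging the Gaussian field.} Let $t_0'=(t'-L)_+$. By It\^o's isometry and the stationarity of the noise,
\[
\cJ_{t'}(\hat w)=\cJ(\omega^\circ,p^\circ,z^\circ(t'))+\sigma^2\int_0^{t'-t_0'}2\E_\zeta\ip{O_{p^\circ}e^{s'A}h}{Ve^{s'A}h}\dd s'+\mathcal Y(t'),
\]
where $\mathcal Y(t')$ is $\mathcal F_{t'}$-measurable and has conditional mean zero given $\mathcal F_{t_0'}$. Multiplying $\mathcal Y(t')$ by $\mathbf 1_{t_0'\le t_*}$ preserves these properties and changes nothing for $t'\le t_*$. Its conditional variance is $O(\sigma^2|z^\circ|^{2N}+\sigma^4)$, so $\E\int|\mathcal Y|^2\lesssim\sigma^2$.

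For each $t'\in[0,L)$, the sequence $(\mathcal Y(t'+lL))_{l\ge0}$ consists of martingale differences. Doob's inequality, integrated over $t'$, gives
\[
\E\sup_t\Bigl|\int_0^t\mathcal Y\Bigr|^2\lesssim L\sigma^2.
\]
In the term with $h$, we replace the upper limit by $\infty$ and $(\omega^\circ,p^\circ)$ by $(\omega,p)(t')$. By \eqref{eq:disp} and continuity in the parameters, the integrated error is $O((\eps+L^{-5/4})\mathcal B+L\sigma^2)$.

\emph{Step 4: averaging the internal mode.} Put $J=\cJ(\omega,p,z)$ along the solution, and $J=0$ at negative times. The function $\cJ$ is a homogeneous polynomial of degree $2N$ in $(z,\bar z)$ with continuous coefficients. By Lemma~\ref{lem:freeze},
\[
J(s')=\cJ(\omega^\circ,p^\circ,z^\circ(s'))+O(\eps n(t')^2)\qquad\text{for }t'-L\le s'\le t'.
\]
Taking $s'=t'$ lets us replace the first term in Step~3 by $J(t')$. Since $z^\circ$ rotates uniformly, averaging over $s'$ and using Lemma~\ref{lem:rates} gives
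\[
\frac1L\int_{t'-L}^{t'}J=jb^2(1,p,|p|^2-\omega+N\lambda)+O(L^{-1}b^2+\eps n^2)\quad\text{at time }t'.
\]
The integrals over $[s,t]$ of $J$ and of this moving average differ by $O(L\delta^{2N})$.

We insert Steps 2--4 into \eqref{eq:ito} and use \eqref{eq:linflux} and \eqref{eq:bdry}. This gives \eqref{eq:balance} with
\[
|\mathcal E(s,t)|\lesssim\delta^3+L\delta^{2N}+(\eps+L^{-1/8})\mathcal B+\oP.
\]
Choose $L$ large and then $\delta$ small.
\end{proof}

\subsection{Smallness of the internal mode}
\begin{lemma}\label{lem:z}
For every sufficiently small $\delta$, $\PP[|z(t_*)|=\delta]\to0$ as $\sigma\to0$.
\end{lemma}
\begin{proof}
Work on the event $|z(t_*)|=\delta$. There is a time $s\in[(t_*-\sigma^{-1})_+,t_*]$ such that
\[
b(s)^2+\mu(s)-\mu(s-\sigma^{-1/2})\le2\mu_0\sigma^{1/2}.
\]
Indeed, take $s=0$ if $t_*\le\sigma^{-1}$, and otherwise average the left-hand side over the interval. Let $t$ be the first time after $s$ at which $\mu(t)-\mu(s)=\delta^2$, or $t=t_*$ if there is no such time. In both cases
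\begin{equation}\label{eq:large}
|z(t)|^2+\mu(t)-\mu(s)\ge\delta^2.
\end{equation}

Proposition~\ref{prop:balance} holds for all pairs of times simultaneously, so it applies to these random times. On subintervals of $[s,t]$ it gives $|\mathcal E|\le2\theta\delta^2+\oP$. The martingales in \eqref{eq:balance} have brackets $O(\sigma^2)\dd t$, so their increments over intervals of length at most $\sigma^{-1}$ are uniformly $\oP$. The same is true of the drift terms containing $\sigma^2$.

Since $\Psi$ is radial,
\[
\cC(\Theta)=\bigl(\|\Psi\|_{L^2}^2,\ p\|\Psi\|_{L^2}^2,\ E(\Psi)+|p|^2\|\Psi\|_{L^2}^2\bigr),\qquad\|\Psi\|_{L^2}^2=m(\omega)+O(|z|^2).
\]
Write $\omega_s=\omega(s)$ and $p_s=p(s)$, and assume $\theta\le1$. Because $m'>0$, the mass and momentum components of \eqref{eq:balance} give
\[
|\omega-\omega_s|+|p-p_s|\lesssim\delta^2+\oP\quad\text{on }[s,t].
\]

Now take the scalar product of \eqref{eq:balance} with $(\omega_s+|p_s|^2,-2p_s,1)$. The left-hand side becomes the increment of $E(\Psi)+(\omega_s+|p-p_s|^2)\|\Psi\|_{L^2}^2$. The function $Q_{\omega_s}$ is a critical point of $E+\omega_s\|\cdot\|_{L^2}^2$, with quadratic part $\ip{\cL\,\cdot}\cdot$. By \eqref{eq:psi}, the increment equals
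\[
\lambda(\omega_s)|z(t)|^2+O(\delta^3)+\oP.
\]
The right-hand side becomes
\[
-\int_s^t\bigl(N\lambda+\omega_s-\omega+|p-p_s|^2\bigr)jb^2\dd t'+O(\theta\delta^2)+\oP.
\]
Using (H4), we conclude that
\[
|z(t)|^2+\mu(t)-\mu(s)\le C(\theta+\delta)\delta^2+\oP,
\]
with $C$ independent of $\theta$ and $\delta$. For small $\theta$ and $\delta$, this is compatible with \eqref{eq:large} only on an event whose probability tends to zero.
\end{proof}

\subsection{Identification of the limit}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Keep $R_1$ and $R_2$ fixed for now. The probability that the last condition in \eqref{eq:stop} occurs is $O(\sigma^{-2}\sigma^{8/3})$, by the BDG inequality with exponent $8$. By Lemma~\ref{lem:z} and \eqref{eq:sup}, the two conditions involving $\delta$ also occur with vanishing probability.

By a diagonal argument, we may let $\theta$ and $\delta$ tend to zero with $\sigma$ so slowly that these statements and \eqref{eq:mean} remain true, and $\mathcal E=\oP$. Then $\|u-U(q)\|_{L^\infty}\lesssim\delta\to0$ on $[0,t_*]$, which is assertion~(2).

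\emph{The mass.} Let $(\hat m,\hat P,\hat E)(t)$ be $\cC(u(0))$ plus the right-hand side of \eqref{eq:balance}, with $s=0$ and without $\mathcal E$. Then
\[
(\hat m,\hat P,\hat E)=\bigl(m(\omega),\ m(\omega)p,\ E(Q_\omega)+m(\omega)|p|^2\bigr)+\oP.
\]
Put $\hat\omega=m^{-1}(\hat m)$ and $\hat p=\hat P/\hat m$. We stop these processes if $\hat\omega$ leaves a compact neighbourhood of $I_0$ in $I$, which happens with vanishing probability. We have $\hat\omega-\omega=\oP$, $\hat p-p=\oP$ and
\[
\mathcal H:=\hat E-\frac{|\hat P|^2}{\hat m}-E(Q_{\hat\omega})=\oP.
\]
The process $\hat m$ is nonincreasing, with total variation $O(1)$. Since $\partial_\omega E(Q_\omega)=-\omega m'(\omega)$, It\^o's formula gives
\begin{align*}
\mathrm d\mathcal H={}&\lambda(\sigma^2\Gamma_d-Njb^2)\dd t+\bigl(\hat\omega-\omega+|p-\hat p|^2\bigr)\dd\hat m\\
&+2(p-\hat p)\cdot\mathrm d\cM+\sigma^2m\Bigl(1-\frac m{\hat m}\Bigr)\tr\Sigma\dd t.
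\end{align*}
The last three terms integrate to $\oP$, and hence so does the first.

If there is an internal mode, then $1/\lambda(\hat\omega)$ has total variation $O(1)$ and equals $1/\lambda(\omega)+\oP$. Integrating by parts against this function, we obtain
\begin{equation}\label{eq:slave}
N\int_0^tj(\omega)|z|^{2N}\dd t'=\sigma^2\int_0^t\Gamma_d(\omega)\dd t'+\oP.
\end{equation}
Without an internal mode, \eqref{eq:slave} is trivial. It follows that $\mu(t_*)\le\mu_0-1+\oP$ and that
\[
m(\omega(t))=\tilde m(t)+\oP,\qquad\tilde m(t):=m(\omega_0)-\sigma^2\int_0^t\Gamma(\omega)\dd t'.
\]
As $\Gamma$ is continuous and positive, $\tilde m'=-\sigma^2\Gamma(m^{-1}(\tilde m))(1+\oP)$. Separation of variables gives $\omega(t)=\bar\omega(\sigma^2t)+\oP$ on $[0,t_*]$. So the conditions $\mu=\mu_0$ and $\omega\in\partial I_0$ occur with vanishing probability.

\emph{The momentum and the position.} We have $\mathrm d\hat p=(\mathrm d\cM+(p-\hat p)\dd\hat m)/\hat m$. Hence $p=\tilde p+\oP$ on $[0,t_*]$, where
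\[
\tilde p(t)=p_0-\sigma\int_0^t\frac1{m(\bar\omega(\sigma^2s))}\int Q_{\bar\omega(\sigma^2s)}\bigl(x-y(s\wedge t_*)\bigr)^2\,\nabla\mathrm dW(s,x)\dd x.
\]
The noise is stationary in space, so the martingale $\tilde p(\sigma^{-2}\tau)$ has the deterministic bracket $\int_0^\tau\Sigma(\bar\omega)$. By L\'evy's characterization, it has the same law as $\bar p$. Moreover, \eqref{eq:q} and \eqref{eq:mean} give
\[
\sigma^2y(t)=2\sigma^2\int_0^tp\dd t'+\oP.
\]

\emph{Removing the cutoffs.} Only the conditions $|p|=R_1$ and $\|\eta\|_{H^2}=R_2$ remain. The constant in \eqref{eq:sup} does not depend on $R_2$, so
\[
\limsup_{\sigma\to0}\PP[t_*<T\sigma^{-2}]\le\PP\Bigl[\sup_{[0,T]}|\bar p|\ge R_1-1\Bigr]+C(R_1)R_2^{-8}.
\]
The right-hand side tends to zero if we let first $R_2\to\infty$ and then $R_1\to\infty$. A final diagonal choice of $R_1$, $R_2$ and $\delta$ as functions of $\sigma$ proves all three assertions.
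\end{proof}

\appendix

\section{The refined profile}\label{app:profile}
\begin{proof}[Proof of Lemma~\ref{lem:profile}]
We seek $\Psi=Q+\psi[z]+\sum_{l=2}^{N-1}\Psi_l$ and $\alpha=(0,-i\lambda z,\omega)+\sum_{l=2}^N\alpha_l$. Here $\Psi_l\in\operatorname{Ran}P$ and $\alpha_l$ are homogeneous of degree $l$ in $(z,\bar z)$. In degrees $0$ and $1$, \eqref{eq:profile} holds by (H1) and \eqref{eq:psi}. In degree $l\ge2$ the defect is
\[
A\Psi_l-D_z\Psi_l[-i\lambda z]-\bigl(\alpha_{\omega,l}\,\partial_\omega Q+\psi[\alpha_{z,l}]+i\alpha_{\gamma,l}Q\bigr)+B_l,
\]
where $B_l$ is radial, has Schwartz coefficients, and is determined by the terms of lower degree. The bracket parametrizes the radial part of $\operatorname{Ran}(1-P)$. We choose $\alpha_l$ so that it equals $(1-P)B_l$.

For $l\le N-1$ we must solve $A\Psi_l-D_z\Psi_l[-i\lambda z]=-PB_l$. After complexification, the operator $D_z(\cdot)[-i\lambda z]$ is diagonal on homogeneous polynomials of degree $l$. Its eigenvalues are $in\lambda$ with integers $|n|\le l$. Since $|n|\lambda<\omega$, they lie in the resolvent set of $A$ restricted to $\operatorname{Ran}P$. So there is a unique solution, which is radial and smooth in $\omega$.

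The constant-coefficient part of $A$ has a resolvent at these points which preserves polynomial weights and gains two derivatives. Moving $V\Psi_l$ to the right-hand side and iterating shows that $\Psi_l$ and its $\omega$-derivatives have Schwartz coefficients. Finally, set $K=PB_N$. Taylor's formula bounds the remainder.
\end{proof}

\section{Computation of the emission rates}\label{app:rates}
\begin{proof}[Proof of Lemma~\ref{lem:rates}]
Let $v(s)=e^{sA}h$. The operators $O_p$ are symmetric and commute with $i(\Delta-\omega)$. Hence
\[
\frac{\mathrm d}{\mathrm ds}\ip{O_pv}v=2\ip{O_pv}{Vv}=O\bigl(k(s)^2\|h\|_Y^2\bigr).
\]
So the limit in \eqref{eq:rates} exists, and the left-hand side of \eqref{eq:linflux} equals $\E_\zeta\lim_{s\to\infty}\ip{O_pv}v$. Continuity of $\Gamma_c$ and $\rho$ follows from Proposition~\ref{prop:disp} by dominated convergence. Continuity of the other functions is then clear.

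The law of $\zeta$ is invariant under $x\mapsto-x$, so $\E_\zeta\ip{-i\nabla v}v=0$. The form $\ip{\cL v}v$ is conserved and its potential part tends to zero. Therefore
\[
\E_\zeta\lim_{s\to\infty}\ip{O_pv}v=\Gamma_c\,(1,p,|p|^2-\omega)+(0,0,\E_\zeta\ip{\cL h}h).
\]
The spectral projections commute with complex conjugation, so
\[
-i\zeta Q=h+\psi[z_\zeta]+i(c_0+c_1\cdot x)Q
\]
with real $c_0$ and $c_1$. Pairing with $\psi_2$, $i\psi_1$ and $i\nabla Q$ gives $z_\zeta=-i\int\zeta Q\psi_1$ and $c_1=-m^{-1}\int Q^2\nabla\zeta$. The three summands are orthogonal for $\ip{\cL\,\cdot}\cdot$. Since $L_-Q=0$, we have $\ip{L_-(\phi Q)}{\phi Q}=\int Q^2|\nabla\phi|^2$ for real $\phi$. It follows that
\[
\int Q^2|\nabla\zeta|^2=\ip{\cL h}h+\lambda|z_\zeta|^2+m|c_1|^2.
\]
Taking expectations proves \eqref{eq:linflux}.

By (H3) for negative times, $\|h\|_{L^2}\le C_\omega\|v(s)\|_{L^2}$. Thus $\Gamma_c=0$ would imply $h=0$ almost surely, and $\zeta$ would take values in a fixed finite-dimensional space. This is impossible, because its covariance is nonzero and tends to zero at infinity. Hence $\Gamma_c>0$.

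It remains to average $\cJ$. By homogeneity we may take $|z|=1$. Duhamel's formula and Fubini's theorem, justified by \eqref{eq:disp}, give
\[
\rho(e^{-i\lambda t})=\sum_{|l|\le N}e^{-il\lambda t}\int_0^\infty e^{is(\Delta-\omega+l\lambda)}F_l\dd s.
\]
The $F_l$ belong to $H^2$ with every polynomial weight. Let $(\cdot,\cdot)$ be the complex inner product. The mean of $\cJ$ over one period is
\begin{multline*}
\sum_{|l|\le N}\int_\R\bigl(e^{is(\Delta-\omega+l\lambda)}F_l,O_pF_l\bigr)\dd s\\
=2\pi\sum_{|l|\le N}\int\delta_0(|\xi|^2+\omega-l\lambda)\,\bigl(1,p+\xi,|p+\xi|^2\bigr)|\hat F_l|^2\dd\xi.
\end{multline*}
Only $l=N$ contributes, because $(N-1)\lambda<\omega$. Since $F_N$ is radial, the terms odd in $\xi$ vanish. The sum is therefore $j\,(1,p,|p|^2+N\lambda-\omega)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} W.~K. Abou Salem and C.~Sulem, \emph{Stochastic acceleration of solitons for the nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 41 (2009).
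\bibitem{BKKS} F.~G. Bass, Yu.~S. Kivshar, V.~V. Konotop and Yu.~A. Sinitsyn, \emph{Dynamics of solitons under random perturbations}, Phys. Rep. 157 (1988).
\bibitem{dBD2} A.~de Bouard and A.~Debussche, \emph{The stochastic nonlinear Schr\"odinger equation in $H^1$}, Stochastic Anal. Appl. 21 (2003).
\bibitem{dBD} A.~de Bouard and A.~Debussche, \emph{Random modulation of solitons for the stochastic Korteweg--de Vries equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007).
\bibitem{dBF} A.~de Bouard and R.~Fukuizumi, \emph{Modulation analysis for a stochastic NLS equation arising in Bose--Einstein condensation}, Asymptot. Anal. 63 (2009).
\bibitem{BP} V.~S. Buslaev and G.~S. Perelman, \emph{On the stability of solitary waves for nonlinear Schr\"odinger equations}, Amer. Math. Soc. Transl. Ser.~2, 164 (1995).
\bibitem{Cu} S.~Cuccagna, \emph{Stabilization of solutions to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 54 (2001).
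\bibitem{CMa} S.~Cuccagna and M.~Maeda, \emph{Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method}, arXiv:2111.02681.
\bibitem{CMi} S.~Cuccagna and T.~Mizumachi, \emph{On asymptotic stability in energy space of ground states for nonlinear Schr\"odinger equations}, Comm. Math. Phys. 284 (2008).
\bibitem{DP} D.~A. Dawson and G.~C. Papanicolaou, \emph{A random wave process}, Appl. Math. Optim. 12 (1984).
\bibitem{ES} M.~B. Erdo\u{g}an and W.~Schlag, \emph{Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II}, J. Anal. Math. 99 (2006); arXiv:math/0504585.
\bibitem{FX} C.~Fan and W.~Xu, \emph{Decay of the stochastic linear Schr\"odinger equation in $d\ge3$ with small multiplicative noise}, arXiv:1812.06661.
\bibitem{GS} Z.~Gang and I.~M. Sigal, \emph{Relaxation of solitons in nonlinear Schr\"odinger equations with potential}, Adv. Math. 216 (2007).
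\bibitem{Ga} J.~Garnier, \emph{Asymptotic transmission of solitons through random media}, SIAM J. Appl. Math. 58 (1998).
\bibitem{GWW} M.~V. Gnann, R.~W.~S. Westdorp and J.~van Winden, \emph{Solitary waves in a stochastic parametrically forced nonlinear Schr\"odinger equation}, arXiv preprint (2024).
\bibitem{HZ} J.~Holmer and K.~Z. Zhang, \emph{A closed speed--position SDE for KdV solitons under multiplicative noise}, arXiv:2611.37818.
\bibitem{MKS} F.~Maucher, W.~Krolikowski and S.~Skupin, \emph{Stability of solitary waves in random nonlocal nonlinear media}, arXiv:1202.2074.
\bibitem{Pe} D.~S. Petrov, \emph{Quantum mechanical stabilization of a collapsing Bose--Bose mixture}, Phys. Rev. Lett. 115 (2015).
\bibitem{Si} I.~M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
\bibitem{WH} R.~W.~S. Westdorp and H.~J. Hupkes, \emph{Stability of stochastically forced solitons in the Korteweg--de Vries equation}, arXiv preprint (2025).
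\end{thebibliography}

\end{document}
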